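\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{propos}[subsection]{Proposition}
\newtheorem{defn}[subsection]{Definition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exc}{Exc}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Wc}{\mathcal W}
\newcommand{\I}{\mathsf I}
\newcommand{\J}{\mathsf J}
\newcommand{\vare}{\varepsilon}

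\begin{document}
\title[Effective avoidance without arithmeticity]{An effective avoidance principle for unipotent flows without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a polynomially effective form of Dani--Margulis linearization for every lattice in every connected Lie group. Lindenstrauss, Margulis, Mohammadi and Shah proved such a theorem for arithmetic lattices. Besides removing that assumption, we locate the obstruction for an orbit of length $T$ with accuracy $T^{-1}$, which is optimal, instead of $T^{-1/D}$. The constants depend only on the dimension of the group and, polynomially, on the covolume. The results hold for polynomial trajectories in several variables, and in a weaker form for all discrete subgroups.
\end{abstract}
\maketitle

\section{Introduction}

The linearization technique of Dani and Margulis \cite{DM} bounds the time that a unipotent orbit in $G/\Gamma$ spends near the points whose orbits lie in proper homogeneous subsets. It is the usual way of passing from Ratner's measure classification \cite{Ra} to statements about individual orbits. It applies to any discrete subgroup of a connected Lie group, but it comes without rates.

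Lindenstrauss, Margulis, Mohammadi and Shah \cite{LMMS} obtained a version with polynomial rates when $\Gamma$ is arithmetic. They measure a subgroup by its height, and they compare different subgroups using effective forms of the Nullstellensatz and of the \L ojasiewicz inequality. A general lattice has no rational structure to which these tools could be applied.

In this paper we remove the arithmeticity assumption, measuring a subgroup by the volume of its orbit. We also obtain the optimal rate in the length of the orbit, which is new for arithmetic lattices as well. Here we state the result for one-parameter groups; the general statements are in \S\ref{sec:statements}.

Let $G$ be a connected Lie group of dimension $d$. Fix a Euclidean norm on $\gf=\mathrm{Lie}(G)$, scaled so that
\begin{equation}\label{eq:norm}
\|[v,w]\|\le\|v\|\,\|w\|.
\end{equation}
It induces a norm on $\wedge\gf$ and a right invariant Riemannian metric on $G$. Let $\Gamma<G$ be discrete and $X=G/\Gamma$. Put
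\[
\inj(x)=\min\bigl(1,\ \inf\{\|w\|: w\neq0,\ \exp(w)x=x\}\bigr),\qquad X_\eta=\{x:\inj(x)\ge\eta\}.
\]
Let $\Hc$ be the family of all closed connected subgroups $H$ such that $H\cap\Gamma$ is a lattice in $H$. For $H\in\Hc$ choose $v_H\in\wedge^{\dim H}\mathrm{Lie}(H)$ of norm $\vol(H\Gamma/\Gamma)$, and put $\eta_H(g)=(\wedge^{\dim H}\Ad g)v_H$. Then $\|\eta_H(g)\|=\vol(gH\Gamma/\Gamma)$.

\subsection{Effective linearization for general lattices}
Let $z\in\gf$ be an $\ad$-nilpotent unit vector and $u(t)=\exp(tz)$. The orbit $u(\R)g\Gamma$ lies in $gH\Gamma/\Gamma$ exactly when $z\wedge\eta_H(g)=0$. The next definition is \cite[Def.~1.3]{LMMS} with volumes in place of heights.

\begin{defn}\label{def:dioph}
Let $\vare:\R^+\to(0,1)$ be non-increasing and constant on $(0,1]$, and let $R\ge1$. The point $g\Gamma$ is \textbf{$(\vare,R)$-Diophantine} if
\[
\|z\wedge\eta_H(g)\|\ge\vare(\|\eta_H(g)\|)
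\]
for every $H\in\Hc$ with $H\ne G$ and $\|\eta_H(g)\|\le R$.
\end{defn}

\begin{thm}\label{thm:intro}
There is $A>1$, depending only on $d$, with the following property. Let $\Gamma$ be a lattice and $V=2+\vol(X)$. Let $0<\eta\le1/2$ with $X_\eta\ne\emptyset$, and assume that $\vare(\tau)\le(\eta/\tau)^A$ for $\tau\ge1$. Let $x=g\Gamma$, $T>0$, $R\ge1$, and put
\[
P=\Bigl(\frac{RV}{\eta\,\inj(x)}\Bigr)^A .
\]
Then at least one of the following holds.
\begin{enumerate}
\item The set of $t\in[-T,T]$ for which $u(t)x$ is outside $X_{\eta^A}$ or is not $(\vare,R)$-Diophantine has measure at most $2\eta T$.
\item There is a proper subgroup $H\in\Hc$ such that for all $|t|\le T$
\[
\|\eta_H(u(t)g)\|\le P,\qquad \|z\wedge\eta_H(u(t)g)\|\le P/T.
\]
\item There are $\tau\in[1,R]$ and a nontrivial proper normal subgroup $H\in\Hc$ such that
\[
\|v_H\|\le(\tau/\eta)^A,\qquad\|z\wedge v_H\|\le\vare(\tau)^{1/A}.
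\]
\end{enumerate}
\end{thm}

As in \cite{LMMS}, the set visited in (1) does not depend on $x$. Alternative (2) is impossible if $x$ is $(\vare,P)$-Diophantine and $T>P/\vare(P)$.

The rate $1/T$ cannot be improved. Let $X=\SL_2(\R)/\SL_2(\Z)$, let $U=u(\R)$ be the upper unipotent group, and let $g=\left(\begin{smallmatrix}1&0\\ c/T&1\end{smallmatrix}\right)$ with $c>0$ small. For $|t|\le T$ we have $\|\eta_U(u(t)g)\|\asymp1$ and $\|z\wedge\eta_U(u(t)g)\|\asymp1/T$. Fix $\eta,\vare$ and a large $R$, and let $T\to\infty$. Then (1) and (3) fail. All nontrivial proper members of $\Hc$ are one dimensional, so by Lemma~\ref{lem:intersect} the group in (2) can only be $U$.

The same rate holds in the original normalization by heights, and the same example shows that it is optimal there.

\begin{thm}\label{thm:arith}
In alternative \textup{(2)} of \cite[Thm.~1.4]{LMMS}, which concerns the times $|t|\le e^k$, the factor $e^{-k/D}$ may be replaced by $e^{-k}$, after enlarging the constants $A$ and $E_1$ of that theorem.
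\end{thm}

\subsection{Earlier work and the method}
The effective avoidance results known to us for non-arithmetic $\Gamma$ use Margulis functions. Mohammadi and Oh \cite{MO} proved polynomial isolation of geodesic planes in geometrically finite hyperbolic $3$-manifolds. Sanchez and Seong \cite{SS} proved isolation and avoidance for any lattice in a semisimple group without compact factors. They consider expanding translates inside a semisimple subgroup with finite centralizer, and closed orbits of the finitely many groups containing it.

We take from \cite{LMMS} the overall scheme: an induction on $\dim H$, followed by passage to the stabilizer of $v_H$. The main new step is Proposition~\ref{prop:closing}, which constructs a closed orbit of polynomially bounded volume. We use it for intersections, where it replaces \cite[Lemma~4.12]{LMMS}, and for stabilizers. In both cases we first find many returns by the pigeonhole principle, as is usual in closing lemmas (cf.\ \cite{LMMSW}). O-minimality then turns these returns into a continuous family.

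Two other ideas are borrowed. The non-divergence estimate of \S\ref{sec:nondiv} follows Kleinbock and Margulis \cite{KM}, with Zassenhaus neighborhoods used as by Buenger and Zheng \cite{BZ} in rank one. Lemma~\ref{lem:saturate} quantifies the argument of Dani and Margulis that deduces finiteness of an invariant measure from recurrence; see \cite{Da}.

We do not compute $A$, and we do not treat the $p$-adic factors or friendly measures allowed in \cite{LMMS}.

\section{Notation}

\subsection{} Fix an integer $D\ge1$. Until \S\ref{sec:arith}, all constants, including those implicit in $\ll$ and $\asymp$, depend only on $d$ and $D$. The letters $c$ and $C$ denote small and large constants, and $\star$ denotes a large constant exponent. The parameters $P,Q$ are at least $2$, so their powers absorb constants.

We write $gq$ for the adjoint action on $\wedge\gf$, and $B_G$ for the open unit ball about $e$ in $G$. Put
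\[
\Lc(x)=\{w\in\gf:\exp(w)x=x\},
\]
so that $\Lc(gx)=g\Lc(x)$. Elements of $B_G$ change norms, and hence $\inj$, by bounded factors.

By \eqref{eq:norm}, the Campbell--Hausdorff series converges on a ball of absolute radius. It is analytic there, jointly in its arguments and in the structure constants. Local estimates are therefore uniform over $G$, its subgroups and its quotients. We fix a small constant $r_0$, well inside this radius. Distinct elements of $\Lc(x)$ of norm at most $r_0$ are $\gg\inj(x)$ apart.

\subsection{} A \emph{leaf} of a subalgebra $\hf$ is an orbit in $X$ of the corresponding connected Lie subgroup $H$, with its intrinsic metric and volume. A ball of radius $r\le1$ about $y$ in a leaf has volume $\ll1$ and $\gg\min(r,\inj(y))^d$. Hence, for $r\le\delta$,
\begin{equation}\label{eq:cover}
\text{the part in $X_\delta$ of a leaf of volume $Q$ is covered by $\ll Qr^{-d}$ balls of radius $r$.}
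\end{equation}
A leaf of finite volume meets a small neighborhood of any point in finitely many local pieces, so it is closed and embedded. Then $H$ is closed, being the identity component of the stabilizer of the leaf, and it preserves the volume of the leaf.

For $x=g\Gamma$ put $\Pc(x)=\{\pm\eta_H(g):H\in\Hc\}$. Thus $p\in\Pc(x)$ is a decomposable vector representing a subalgebra $\hf_p$ whose leaf through $x$ has volume $\|p\|$. We have $\Pc(gx)=g\Pc(x)$ and
\begin{equation}\label{eq:lower}
\|p\|\gg\inj(x)^d,\qquad \|w\wedge p\|=\|p\|\operatorname{dist}(w,\hf_p).
\end{equation}
We call $p$ \emph{proper} if $\hf_p\ne\gf$. The trivial group gives $p=\pm1$.

\subsection{} A \emph{polynomial trajectory} is a smooth map $\phi:\I=[0,1]^l\to G$, with $l\le D$, such that $\Ad\phi$ and the velocities
\[
\omega_i=(\partial_i\phi)\phi^{-1}\in\gf
\]
are polynomials of degree at most $D$. A \emph{quasi-unipotent trajectory} is a map $s\mapsto\exp(sw)$ on $\I=[0,1]$, where $\ad w$ has purely imaginary eigenvalues. A \emph{trajectory} is either of these.

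Given a trajectory $\phi$, call $f$ \emph{admissible} if it is the maximum of finitely many functions $\|L\phi(s)q\|$, with $L$ linear and $q\in\wedge\gf$. There is a constant $\alpha>0$ such that for every box $\J\subset\I$ and every $E\subset\J$ of positive measure
\begin{equation}\label{eq:remez}
\sup_\J f\ll(|\J|/|E|)^{1/\alpha}\sup_Ef .
\end{equation}
In the polynomial case this is the Remez inequality \cite{BG}, which also applies to $\|\omega_i\wedge\phi q\|$. In the quasi-unipotent case it is Nazarov's inequality \cite{Na}: a sum $f$ of $n$ exponentials with imaginary exponents satisfies $\sup_\J|f|\le(C|\J|/|E|)^{n-1}\sup_E|f|$, with $C$ absolute. Polynomial coefficients are obtained by letting exponents coalesce.

\begin{lemma}\label{lem:cover}
Let $\{f_i\}$ be a family of admissible functions with $\sup_\I f_i\ge1$, and let $0<\delta<1$. Let $E$ be the set of $s$ for which there is an $i$ with $f_i(s)\le\delta$ and $f_j(s)\ge1$ for all $j\neq i$. Then $E$ has outer measure $\ll\delta^\alpha$.
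\end{lemma}

\begin{proof}
For $s\in E$ with index $i$, take the largest open cube centered at $s$ such that $f_i<1$ on its intersection $\J_s$ with $\I$. Then $\sup_{\J_s}f_i=1$. Every point of $E\cap\J_s$ has index $i$, so $|E\cap\J_s|\ll\delta^\alpha|\J_s|$ by \eqref{eq:remez}. Now apply the Besicovitch covering theorem.
\end{proof}

Below, \emph{definable} refers to the o-minimal structure $\R_{\rm an}$, generated by polynomials and restricted analytic functions. We use three of its properties \cite{vdDM}. Definable families admit definable choice. A definable map is $C^1$ on a definable open set of full measure in its domain. The subsets of $\R$ in a definable family have boundedly many components. The structure constants of $\gf$ will be among the parameters of our families, so the families depend only on $d$ and $D$.

\begin{lemma}\label{lem:omin}
Let $\mathcal Z\subset\I\times[-1,1]^k$ belong to a fixed definable family, and let $\theta>0$. Let $E$ be a set of positive measure contained in the projection of $\mathcal Z$ to $\I$. Then there are a cube $\J\subset\I$ of side $r\gg_\theta|E|$, centered at a point of $E$, and a $C^1$ map $\psi$ on $\J$ with graph in $\mathcal Z$ and $\|\nabla\psi\|\le\theta/r$.
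\end{lemma}

\begin{proof}
Let $\psi$ be a definable section of the projection. On each line parallel to an axis, the set where $\psi$ is $C^1$ splits into $O(1)$ intervals on which the coordinates of $\psi$ are monotone. Hence $\int\|\nabla\psi\|\ll1$. So the set $O_0$ where $\psi$ is $C^1$ and $\|\nabla\psi\|<C/|E|$ contains half of $E$.

Put $O_i=\{s: s+[-r/2,r/2]e_i\subset O_{i-1}\}$. These sets are uniformly definable, so they meet each line in $O(1)$ intervals, and $|O_{i-1}\setminus O_i|\ll r$. If $r$ is a small multiple of $|E|$, then $O_l$ meets $E$. Center $\J$ at a point of $O_l\cap E$.
\end{proof}

\section{Statements of the main theorems: polynomial trajectories}\label{sec:statements}

Let $\mathcal N$ be the compact set of tuples $Z=(z_1,\dots,z_D)$ of $\ad$-nilpotent elements of $\gf$ with $\max\|z_j\|=1$. Fix $Z\in\mathcal N$ and put $\|Z\wedge p\|=\max_j\|z_j\wedge p\|$. Diophantine points are defined as in Definition~\ref{def:dioph}, with $Z$ in place of $z$. The $z_j$ need not generate a nilpotent algebra, and they need not be related to the trajectory.

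\begin{thm}\label{thm:main}
There is $A>1$, depending only on $d$ and $D$, with the following property. Let $\Gamma,V,\eta,\vare,x=g\Gamma,R$ and $P$ be as in Theorem~\ref{thm:intro}, and let $\phi$ be a polynomial trajectory. Then at least one of the following holds.
\begin{enumerate}
\item The set of $s\in\I$ for which $\phi(s)x$ is outside $X_{\eta^A}$ or is not $(\vare,R)$-Diophantine has measure at most $\eta$.
\item There is a proper subgroup $H\in\Hc$ such that for all $s\in\I$ and all $i$
\[
\|\eta_H(\phi(s)g)\|\le P,\qquad\|\omega_i(s)\wedge\eta_H(\phi(s)g)\|\le P.
\]
\item There are $\tau\in[1,R]$ and a nontrivial proper normal subgroup $H\in\Hc$ with $\|v_H\|\le(\tau/\eta)^A$ and $\|Z\wedge v_H\|\le\vare(\tau)^{1/A}$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:intro} is the case $D=d$, $Z=(z,\dots,z)$, $\phi(s)=u((2s-1)T)$, in which $\omega_1=2Tz$.

Real unipotent groups of any dimension are also covered. In the setting of \cite[\S2.9]{LMMS}, let $Z$ list the chosen basis $\{z_i\}$ of $\mathrm{Lie}(U)$ and let $\phi(s)=\lambda_k(\exp\sum(2s_i-1)z_i)$. By the assumption made there on $\lambda$, we have $\exp(tz_j)\phi(s)=\phi(\sigma(t))$ for a polynomial $\sigma$ which is bounded for $|t|\ll_\lambda\|\lambda_k^{-1}\|^{-1}$. Thus $z_j=\sum\sigma_i'(0)\omega_i(s)$, and (2) gives $\|Z\wedge\eta_H(\phi(s)g)\|\ll_\lambda P\|\lambda_k^{-1}\|$.

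For an arbitrary discrete group we have the following, with no dependence on $\Gamma$.

\begin{thm}\label{thm:discrete}
There is $A>1$, depending only on $d$ and $D$, with the following property. Let $\Gamma$ be discrete, let $\phi$ be a trajectory such that $\phi(\I)g\Gamma$ meets $X_{1/Q}$, and let $0<\epsilon\le Q^{-A}$. Then at least one of the following holds.
\begin{enumerate}
\item For all $s$ outside a set of measure $1/Q$, every proper $H\in\Hc$ with $\|\eta_H(\phi(s)g)\|<Q$ satisfies $\|Z\wedge\eta_H(\phi(s)g)\|\ge\epsilon$.
\item Some proper $H\in\Hc$ satisfies $\|\eta_H(\phi(s)g)\|\le Q^A$ and $\|Z\wedge\eta_H(\phi(s)g)\|\le\epsilon^{1/A}$ for all $s\in\I$.
\end{enumerate}
\end{thm}

It is convenient to name the two kinds of obstruction. We say that $p\in\Pc(x)$ is \emph{$(Q,\epsilon)$-persistent} if
\[
\|\phi(s)p\|\le Q\quad\text{and}\quad\|Z\wedge\phi(s)p\|\le\epsilon\qquad\text{for all }s\in\I,
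\]
and that $p$ \emph{$P$-traps} $\phi$ if
\[
\|\phi(s)p\|\le P\quad\text{and}\quad\|\omega_i(s)\wedge\phi(s)p\|\le P\qquad\text{for all $s\in\I$ and all $i$.}
\]
In \S\S\ref{sec:nondiv}--\ref{sec:intersect} the group $\Gamma$ is only assumed to be discrete.

\section{Non-divergence for general discrete subgroups}\label{sec:nondiv}

The next lemma is classical. We recall the proof to see that the constants are uniform.

\begin{lemma}\label{lem:zass}
\begin{enumerate}
\item The elements of $\Lc(x)$ of norm at most $r_0$ generate a nilpotent subalgebra.
\item There is $m=m(d)\in\mathbb N$ such that $m\cdot\operatorname{span}_\Z(\Lc(x)\cap\nf)\subset\Lc(x)$ for every nilpotent subalgebra $\nf$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replace $G$ by the simply connected group of the generated algebra, and $\Gamma$ by the stabilizer of $x$ in it. Let $w$ be a shortest nonzero element of $\Lc(x)$. If $w'\in\Lc(x)$ and $\|w'\|\le r_0$, the logarithm of the commutator of $\exp w$ and $\exp w'$ is shorter than $w$. So it vanishes, and $[w,w']=0$. Thus $w$ is central. Since $\exp w\in\Gamma$, the image of $\Gamma$ in $G/\exp(\R w)$ is discrete. Now use induction on the dimension.

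(2) Let $F$ be the free nilpotent group of rank $d$ and class $d$. The set $\log F$ lies between two commensurable additive lattices \cite[\S5.4]{CG}, so $m\cdot\operatorname{span}_\Z\log F\subset\log F$ for some $m$. The stabilizer of $x$ in the simply connected group of $\nf$ is discrete, hence generated by $d$ elements, hence a quotient of $F$. So $\Lc(x)\cap\nf$ is a linear image of $\log F$.
\end{proof}

Let $\Wc(x)$ be the set of nonzero subspaces $W\subset\gf$ which are spanned by elements of $\Lc(x)$ and lie in a nilpotent subalgebra. By the lemma, $\operatorname{span}_\Z(\Lc(x)\cap W)$ is a lattice in $W$. Let $q_W$ be the wedge of a basis of this lattice. The construction is $G$-equivariant up to sign. By the lemma and Minkowski's second theorem,
\begin{equation}\label{eq:mink}
\|q_W\|\asymp\text{the product of the successive minima of }\Lc(x)\cap W.
\end{equation}

\begin{propos}\label{prop:nondiv}
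Let $\phi$ be a trajectory, and put
\[
\rho=\min\Bigl(r_0,\ \inf_{W\in\Wc(x)}\sup_{s\in\I}\|\phi(s)q_W\|^{1/\dim W}\Bigr).
\]
Then $\rho\gg\sup_s\inj(\phi(s)x)$, and for $0<\delta<1$
\[
|\{s\in\I:\inj(\phi(s)x)<\delta\rho\}|\ll\delta^{\alpha/2d}.
\]
\end{propos}

\begin{proof}
The first claim follows from \eqref{eq:mink}. Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima of $\Lc(\phi(s)x)$, truncated at $r_0$, and put $\lambda_{d+1}=r_0$. Fix $j\ge1$, put $K=2^{j/d}$, and consider those $s$ with $2^{-j-1}\rho\le\lambda_1<2^{-j}\rho$.

There is a first index $k$ with $\lambda_{k+1}\ge K\lambda_k$, and it satisfies $\lambda_k<\rho/K$. By Lemma~\ref{lem:zass}, the vectors of norm at most $\lambda_k$ span $\phi(s)W$ for some $k$-dimensional $W\in\Wc(x)$. By \eqref{eq:mink},
\[
(2^{-j}\rho)^k\ll\|\phi(s)q_W\|\ll\rho^k/K,\qquad\|\phi(s)q_{W'}\|\gg K\|\phi(s)q_W\|
\]
for every other $W'\in\Wc(x)$ of dimension $k$.

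Thus $\|\phi(s)q_W\|$ lies in one of $O(j)$ dyadic intervals $(\tau/2,\tau]$. For fixed $k$ and $\tau$, apply Lemma~\ref{lem:cover} to the functions $\|\phi q_W\|/(cK\tau)$ with $\dim W=k$. Their suprema are at least $1$ because $cK\tau\le\rho^k$. So the $s$ under consideration have total measure $\ll jK^{-\alpha}$. Sum over $j$.
\end{proof}

\section{Construction of closed orbits of small volume}

Let $\mf\subset\gf$ be a subalgebra, $M$ the simply connected group with Lie algebra $\mf$, and $M'=[M,M]$. Let $Y$ be a leaf of $\mf$, possibly of infinite volume. We fix a small constant $\kappa\le2^{-d-1}$; one more condition on it appears in the proof of Proposition~\ref{prop:closing}. A \emph{$P$-chain} on $Y$ is a sequence of closed sets $\Omega_0\subset\dots\subset\Omega_{d+3}\subset Y$ such that
\begin{enumerate}
\item[(C1)] $\Omega_0\subset X_{1/P}$, \ $B_M\Omega_0\subset\Omega_1$, and $\vol(\Omega_{d+3})\le P$;
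\item[(C2)] if $j<d+3$, $y\in\Omega_j$, and $\exp(sw)$ is a quasi-unipotent trajectory with $w\in\mf$, then $\exp(sw)y\in\Omega_{j+1}$ for all $s$ outside a set of measure $\kappa$.
\end{enumerate}

\begin{lemma}\label{lem:saturate}
For a $P$-chain, $\vol(M'B_M\Omega_0)\ll P$.
\end{lemma}

\begin{proof}
Write $[\mf,\mf]=\mathfrak k+\mathfrak s+\nf$, where $\mathfrak k$ and $\mathfrak s$ are the compact and noncompact parts of a Levi subalgebra and $\nf=[\mf,\operatorname{rad}\mf]$. The elements of $\nf$ act nilpotently on $\gf$. Choose a basis $w_1,\dots,w_k$ of $\nf$ whose initial segments span ideals of $\nf$. Choose a nilpotent $w_{k+1}\in\mathfrak s$ with nonzero component in each simple factor.

The group $M'$ preserves the volume of $Y$. Let $\Pi_i$ be the orthogonal projection of $L^2(Y)$ onto the $\exp(\R w_i)$-invariant functions. Let $\Pi_{k+2}$ be the average over the compact group $K$ of $\mathfrak k$. By the Mautner phenomenon \cite{Mo}, a vector fixed by $\exp(\R w_{k+1})$ is fixed by the group of $\mathfrak s$. Each successive group normalizes the product of the preceding ones, so $\Pi=\Pi_{k+2}\cdots\Pi_1$ takes values in the $M'$-invariant functions.

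By the mean ergodic theorem, each $\Pi_i$ is positive and does not increase the integral of a nonnegative function. Moreover,
\begin{equation}\label{eq:half}
\Pi_i1_{\Omega_{j+1}}\ge\tfrac12\,1_{\Omega_j}\quad\text{a.e.}
\end{equation}
For $i\le k+1$ this follows from (C2). For $K$, let $y\in\Omega_j$ and consider the open set $\{m\in K:my\notin\Omega_{j+1}\}$. Applying (C2) to dense one-parameter subgroups, we see that it has Haar measure at most $\kappa$ in every maximal torus. By Weyl's integration formula its measure in $K$ is at most $2^d\kappa\le1/2$.

By \eqref{eq:half}, the $M'$-invariant set $\{\Pi1_{\Omega_{d+3}}\ge2^{-d-2}\}$ contains $\Omega_1$ up to a null set. Its volume is at most $2^{d+2}P$. Since $B_M\Omega_0\subset\Omega_1$ is open, $M'B_M\Omega_0$ is a countable union of its translates, and the lemma follows.
\end{proof}

\begin{propos}\label{prop:closing}
Let $\phi$ be a polynomial trajectory and $\J\subset\I$ a cube of side $r\ge1/P$. Let $\beta:\J\to B_G$ be $C^1$ with $\|(\partial_i\beta)\beta^{-1}\|\le1/r$, and put $h=\beta\phi$. Assume that $(\partial_ih)h^{-1}\in\mf$ for all $i$, so that $h(\J)x$ lies in a leaf $Y$ of $\mf$. Assume that $Y$ has a $P$-chain with $h(s)x\in\Omega_0$ for all $s\in\J$ outside a set of measure $\kappa|\J|$.

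Then there is $p\in\Pc(x)$ which $P^\star$-traps $\phi$ and satisfies $h(s)\hf_p\subset\mf$ for $s\in\J$.
\end{propos}

\begin{proof}
By \eqref{eq:remez} it suffices to prove the bounds on $\J$. After rescaling we may assume that $\J=\I$. Fix $s_0$ with $y_0=h(s_0)x\in\Omega_0$, and let $\Lambda$ be the stabilizer of $y_0$ in $M$. By (C1), $\Omega_0$ is covered by $n\ll P^{d+1}$ balls of radius $2$ in $Y$. Put $L=100n$.

\emph{The subgroup.} For a subspace $\ff$ with $[\mf,\mf]\subset\ff\subset\mf$, let $\pi_\ff:M\to\mf/\ff$ be the natural homomorphism. It is a Riemannian submersion with connected kernel. Write $\pi=\pi_{[\mf,\mf]}$.

Start with $\ff=[\mf,\mf]$. As long as $\pi_\ff(\Lambda)$ has a nonzero element of norm less than $L$, enlarge $\ff$ by the line through that element. After at most $d$ steps we reach an ideal $\ff$ with two properties:
\begin{enumerate}
\item[(a)] the group $\Sigma=\pi_\ff(\Lambda)$ is $L$-separated;
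\item[(b)] $\ff/[\mf,\mf]$ is spanned by elements of $\pi(\Lambda)$, and lies within distance $dL$ of $\pi(\Lambda)$.
\end{enumerate}
Let $F=\ker\pi_\ff$. The $F$-orbits in $Y$ are the fibers of the Riemannian submersion $Y\to(\mf/\ff)/\Sigma$.

\emph{Its volume.} An element $m\in M$ multiplies volume on $Y$ by $\Delta(m)=\det(\Ad m|_\mf)$. It multiplies the volume of $F$-orbits by the same factor, since it acts trivially on $\mf/\ff$. For $y=my_0\in\Omega_0$ put
\[
O_y=M'B_My=\{m'y_0:\operatorname{dist}(\pi(m'),\pi(m)+\pi(\Lambda))<1\}.
\]
This open set is $\Lambda$-invariant, and has volume $\ll P$ by Lemma~\ref{lem:saturate}. Hence $\Delta=1$ on $\Lambda$, and by (b) also on $F$. Again by (b), $FB_My$ is covered by $\ll L^d$ translates $m'O_y$ with $\Delta(m')\ll1$. By (a) and the coarea formula, $\vol(FB_My)\asymp\vol(Fy)$. Therefore
\begin{equation}\label{eq:volF}
\vol(Fy)\ll L^dP\qquad\text{for all }y\in\Omega_0.
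\end{equation}

Let $q\in\Pc(y_0)$ represent $\ff$, and put $p=h(s_0)^{-1}q\in\Pc(x)$. Lift $h(s)h(s_0)^{-1}$ to a $C^1$ map $m(s)\in M$. Then $h(s)p=\Delta(m(s))q$, so $h(s)\hf_p=\ff$. By \eqref{eq:volF}, $\|\phi(s)p\|\le P^\star$ for at least half of the $s$, and so by \eqref{eq:remez} for all $s$.

\emph{The transverse speed.} Fix $i$, and put $f=\omega_i\wedge\phi p$ and $a(s)=\pi_\ff(m(s))$. We may assume $f\not\equiv0$. Embed $\mf/\ff$ isometrically in $\wedge\gf$ by $w\mapsto w\wedge q/\|q\|$. Since $(\partial_ih)h^{-1}=(\partial_i\beta)\beta^{-1}+\beta\omega_i$, we have
\begin{equation}\label{eq:speed}
\Bigl\|\partial_ia-\frac{\beta f}{\|\beta\phi p\|}\Bigr\|\le1.
\end{equation}
By \eqref{eq:remez} there is a point where both $\|f\|$ and $\|\phi p\|$ are comparable to their suprema. Let $v$ be the value of the fraction in \eqref{eq:speed} at this point. It suffices to show that $\|v\|\ll n$, and we may assume $\|v\|\ge4$.

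The polynomials $f$ and $\phi p$ have bounded degree and $\beta$ has bounded derivative. So $\|\partial_ia-v\|\le\|v\|/2$ on a cube whose side $c_1$ depends only on $d$ and $D$. We require $\kappa\le c_1^D/4$. Then this cube contains a segment of length $c_1$, parallel to the $i$-th axis, on at least half of which $h(s)x\in\Omega_0$. At these points $a(s)$ is within distance $2$ of one of $n$ cosets of $\Sigma$.

On the segment, $a$ multiplies distances by factors between $\|v\|/2$ and $3\|v\|/2$. It therefore spends time at most $8/\|v\|$ in any ball of radius $2$. By (a), it meets at most $1+3c_1\|v\|/L$ of the balls belonging to one coset. Thus
\[
\frac{c_1}2\le n\Bigl(\frac8{\|v\|}+\frac{24c_1}L\Bigr)\le\frac{8n}{\|v\|}+\frac{c_1}4,
\]
which gives $\|v\|\le32n/c_1$.
\end{proof}

\section{Intersections of closed orbits and the Diophantine condition}\label{sec:intersect}

\begin{lemma}\label{lem:intersect}
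There is a constant $A_1$ with the following property. Let $x\in X_{1/Q}$ and $0<\epsilon\le1$. Suppose that $p_1,p_2\in\Pc(x)$ satisfy $\|p_i\|\le Q$ and $\|Z\wedge p_i\|\le\epsilon$. Then there is $p\in\Pc(x)$ with
\[
\hf_p\subset\hf_{p_1}\cap\hf_{p_2},\qquad\|p\|\le Q^{A_1},\qquad\|Z\wedge p\|\le Q^{A_1}\epsilon^{1/A_1}.
\]
\end{lemma}

\begin{proof}
We may assume that $\epsilon\le Q^{-C}$, since otherwise $p=1$ will do. Let $H_i$ be the group of $\hf_i=\hf_{p_i}$, and let $Y_i=H_ix$. By \eqref{eq:lower} there are $z_{ij}\in\hf_i$ with $\|z_{ij}-z_j\|\le\epsilon^{1/2}$. Put $S=\epsilon^{-1/(4dD)}$, and for $s\in[0,1]^D$ define
\[
\phi(s)=\prod_{j=1}^D\exp(Ss_jz_j),\qquad\phi_i(s)=\prod_{j=1}^D\exp(Ss_jz_{ij})\in H_i,\qquad b_i=\phi_i\phi^{-1}.
\]
The preceding results apply to $\phi$, with $dD$ in place of $D$.

We claim that $\log b_i$ has $C^1$ norm $\ll\epsilon^{1/4}$ and is definable, uniformly in all the data. Indeed, $b(t)=\exp(Stz_{ij})\exp(-Stz_j)$ solves
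\[
b^{-1}b'=S\,\Ad(\exp Stz_j)(z_{ij}-z_j),\qquad b(0)=e.
\]
The right side is a polynomial of degree less than $d$ with coefficients $\ll S^d\epsilon^{1/2}$. So $\log b(t)$ is a fixed restricted analytic function of $t\in[0,1]$, these coefficients and the structure constants. The map $b_i$ is the product of $D$ such factors, each conjugated by a partial product of $\phi$. The conjugations are polynomial in $s$ and have norm $\ll S^{d(D-1)}$. The claim follows.

\emph{Returns.} By Proposition~\ref{prop:nondiv}, $\phi(s)x\in X_\delta$ for half of the $s$, where $\delta\asymp1/Q$. For these $s$ we have $\phi_i(s)x\in Y_i\cap X_{\delta/2}$. Cover these two sets by balls of radius $c\delta$, using \eqref{eq:cover}. We obtain a set $E$ of such $s$, with $|E|\ge Q^{-\star}$, and a point $s_0\in E$ with the following property. For each $s\in E$ there are $w_i\in\hf_i$ with $\|w_i\|\ll c\delta$ and $\exp(w_i)\phi_i(s)x=\phi_i(s_0)x$.

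The two small elements
\[
\beta_i=b_i(s_0)^{-1}\exp(w_i)\,b_i(s)\qquad(i=1,2)
\]
both send $\phi(s)x\in X_\delta$ to $\phi(s_0)x$. Hence $\log\beta_1=\log\beta_2$.

Apply Lemma~\ref{lem:omin} to $E$ and the set of all $(s,w_1,w_2)$ with $w_i\in\hf_i$, $\|w_i\|\le r_0$ and $\log\beta_1=\log\beta_2$. We get a cube $\J$ of side $r\ge Q^{-\star}$, centered in $E$, and $C^1$ maps $w_i(s)$ on $\J$, such that $\beta=\beta_1=\beta_2$ has partial derivatives of norm at most $1/r$. Moreover,
\[
h(s):=\beta(s)\phi(s)=\phi(s_0)\gamma(s),\quad\text{where}\quad\gamma(s)=\phi_i(s_0)^{-1}\exp(w_i(s))\phi_i(s)\in H_1\cap H_2.
\]
So the velocities of $h$ lie in $\mf=\phi(s_0)(\hf_1\cap\hf_2)$. The leaf $Y$ of $\mf$ containing $h(\J)x$ lies in both of the leaves $Y_i'=\phi(s_0)Y_i=b_i(s_0)^{-1}Y_i$, whose volumes are $\ll Q$.

\emph{A chain on $Y$.} Suppose two points of $Y\cap X_{\delta'}$ are $c\delta'$-close in both $Y_1'$ and $Y_2'$. The two small vectors taking one point to the other must coincide, so they lie in $\mf$. By \eqref{eq:cover} it follows that
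\[
\vol(Y\cap X_{\delta'})\ll Q^2\delta'^{-2d}.
\]
Put $\Omega_j=Y\cap X_{c^{j+1}\delta}$. For $c$ small, Proposition~\ref{prop:nondiv} shows that this is a $Q^\star$-chain. Applied on $\J$, whose center lies in $E$, it also shows that $h(s)x\in\Omega_0$ outside a set of measure $\kappa|\J|$.

Proposition~\ref{prop:closing} now gives $p\in\Pc(x)$ which $Q^\star$-traps $\phi$, with $\hf_p\subset h(s)^{-1}\mf=\hf_1\cap\hf_2$. Since $\phi(0)=e$ and $\omega_j(0)=Sz_j$, we have $\|p\|\le Q^\star$ and $\|Z\wedge p\|\le Q^\star/S$.
\end{proof}

We can now carry out the induction of \cite[\S7]{LMMS}. Theorem~\ref{thm:discrete} is the case $\hf=\gf$ of the following.

\begin{propos}\label{prop:avoid}
There is a constant $A_2$ with the following property. Let $\hf$ be a subalgebra and $\mathcal F=\{p\in\Pc(x):\hf_p\subsetneq\hf\}$. Let $\phi$ be a trajectory such that $\phi(\I)x$ meets $X_{1/Q}$, and let $0<\epsilon\le Q^{-A_2}$. If no member of $\mathcal F$ is $(Q^{A_2},\epsilon^{1/A_2})$-persistent, then
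\[
\Exc(Q,\epsilon)=\{s:\|\phi(s)p\|<Q\text{ and }\|Z\wedge\phi(s)p\|<\epsilon\text{ for some }p\in\mathcal F\}
\]
has measure at most $1/Q$.
\end{propos}

\begin{proof}
Let $\mathcal F_k$ consist of the $p\in\mathcal F$ with $\dim\hf_p\le k$, and define $\Exc_k$ accordingly. We prove the statement for $\mathcal F_k$, with a constant $a_k$, by induction on $k$. The set $\Exc_0$ is empty, since $\|Z\wedge1\|=1$.

Let $k\geq 1$ and $Q_1=Q^C$. We take $a_k$ large in terms of $C$, $A_1$ and $a_{k-1}$. For $p\in\mathcal F_k/\pm$ put
\[
f_p=\max\bigl(\|\phi p\|/Q_1,\ \|Z\wedge\phi p\|/\epsilon^{1/2}\bigr).
\]
By assumption $\sup f_p\ge1$. If $s\in\Exc_k(Q,\epsilon)$, then $f_p(s)\le Q/Q_1$ for some $p$, and one of three cases occurs.

First, $\phi(s)x$ may lie outside $X_{1/Q_1}$. Second, all the other $f_{p'}(s)$ may be at least $1$. For $C$ large, each of these cases has measure at most $1/(3Q)$, by Proposition~\ref{prop:nondiv} and Lemma~\ref{lem:cover}.

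Otherwise $\phi(s)x\in X_{1/Q_1}$ and $f_{p'}(s)<1$ for some $p'\ne\pm p$. Then $\dim(\hf_p\cap\hf_{p'})<k$, and Lemma~\ref{lem:intersect} gives
\[
s\in\Exc_{k-1}\bigl(Q_1^{A_1+1},\epsilon^{1/(4A_1)}\bigr).
\]
By induction this set also has measure at most $1/(3Q)$.
\end{proof}

\section{Almost invariant vectors}

In this section $\Gamma$ is a lattice, $V=2+\vol(X)$, and $\phi$ is a polynomial trajectory. Put $n=d+5$ and $\kappa'=3^{-D}\kappa/4$. We show that a persistent vector leads to a trapping vector or to a normal subgroup.

\begin{lemma}\label{lem:stab}
Suppose $q\in\wedge^k\gf$ is not fixed by $G$. Let $\widehat X$ be the $G$-orbit of $(x,q)$ in $X\times\wedge^k\gf$, with its topology as a homogeneous space. Let $\widehat\Omega_0\subset\dots\subset\widehat\Omega_n$ be closed subsets of $\widehat X$ such that, for $j<n$,
\begin{enumerate}
\item[(S1)] $B_G\widehat\Omega_j\subset\widehat\Omega_{j+1}$;
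\item[(S2)] if $(y,q')\in\widehat\Omega_j$ and $\psi$ is a quasi-unipotent trajectory fixing $q'$, then $(\psi(s)y,q')\in\widehat\Omega_{j+1}$ outside a set of measure $\kappa$;
\item[(S3)] $\phi(s)(x,q)\in\widehat\Omega_0$ outside a set of measure $\kappa'$;
\item[(S4)] $\widehat\Omega_n$ projects into $X_{1/P}$, with fibers of cardinality at most $P$.
\end{enumerate}
Then some proper $p\in\Pc(x)$ $(PV)^\star$-traps $\phi$.
\end{lemma}

\begin{proof}
Call $s$ good if $\phi(s)(x,q)\in\widehat\Omega_0$. Let $E_0$ be the set of good $s$ such that every cube in $\I$ centered at $s$ has a proportion at least $1-\kappa$ of good points. By (S3) and the maximal inequality, $|E_0|\ge1/2$.

Cover $X_{1/P}$ by $\ll P^dV$ sets $O_i=\{\exp(w)y_i:\|w\|\le r_0\}$. For good $s$ there are $i$ and $w$, with $\|w\|\le r_0$, such that $\exp(w)\phi(s)(x,q)$ is a point of $\widehat\Omega_1$ above $y_i$. By (S4) there are $\ll P^{d+1}V$ such points. So there is $q_0\in Gq$ such that the equation
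\[
\exp(w)\phi(s)q=q_0,\qquad\|w\|\le r_0,
\]
is solvable for all $s$ in a subset of $E_0$ of measure at least $(PV)^{-\star}$.

Lemma~\ref{lem:omin} gives a cube $\J$ of side $r\ge(PV)^{-\star}$, centered in $E_0$, and a $C^1$ map $\beta:\J\to B_G$ with partial derivatives of norm at most $1/r$, such that $\beta\phi q=q_0$. The velocities of $h=\beta\phi$ lie in the Lie algebra $\mf\ne\gf$ of the stabilizer of $q_0$. Let $Y$ be the leaf of $\mf$ containing $h(\J)x$, and put
\[
\Omega_j=\{y\in Y:(y,q_0)\in\widehat\Omega_{j+1}\},\qquad0\le j\le d+3.
\]
Proposition~\ref{prop:closing} will finish the proof once we have bounded $\vol(\Omega_{d+3})$.

If $\exp(w)y_i\in\Omega_{d+3}$ with $\|w\|\le r_0$, then $(y_i,\exp(-w)q_0)\in\widehat\Omega_n$. So $\exp(-w)q_0$ takes at most $P$ values. Two points giving the same value differ by an element $\exp(w')$ which fixes $q_0$, with $\|w'\|\ll r_0$. Expanding the logarithm of its action on $\wedge^k\gf$ in a power series, we see that $w'\in\mf$. Thus $\Omega_{d+3}\cap O_i$ is covered by $P$ unit balls of $Y$, and $\vol(\Omega_{d+3})\ll P^{d+1}V$.
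\end{proof}

For arithmetic groups, a bound like (S4) comes from counting integer vectors. Here it comes from minimality.

\begin{lemma}\label{lem:minimal}
There is a constant $a>1$ with the following property. Suppose $\phi(\I)x$ meets $X_{1/Q}$ and $0<\epsilon\le Q^{-a}$. Let $q\in\Pc(x)$ be $(Q,\epsilon)$-persistent and not fixed by $G$. Assume that no $p\in\Pc(x)$ with $\hf_p\subsetneq\hf_q$ is $(Q^a,\epsilon^{1/a})$-persistent. Then some proper element of $\Pc(x)$ $(V/\epsilon)^\star$-traps $\phi$.
\end{lemma}

\begin{proof}
Choose a large constant $C$, then a constant $b$ large in terms of $C,A_1,A_2$. Put
\[
a=b^{2n+4},\qquad R_j=Q^{b^{n+1-j}},\qquad\delta_j=\epsilon^{b^{j-n-1}}\qquad(0\le j\le n).
\]
Then $R_j=R_{j+1}^b$, \ $\delta_j=\delta_{j+1}^{1/b}$, and $\delta_j\le R_j^{-A_2}$. Let $\widehat\Omega_j$ consist of the $(y,q')\in\widehat X$ such that
\[
\inj(y)\ge C^{-j-1}/Q,\qquad\|q'\|\le C^jQ,
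\]
and for which some $Z'\in\mathcal N$ satisfies both of the following:
\begin{enumerate}
\item[(i)] $\|Z'\wedge q'\|\le C^j\epsilon$;
\item[(ii)] no $p\in\Pc(y)$ with $\hf_p\subsetneq\hf_{q'}$ has $\|p\|<R_j$ and $\|Z'\wedge p\|<\delta_j$.
\end{enumerate}
These sets increase. They are closed, since $\mathcal N$ is compact and the failure of (ii) is an open condition.

For (S1), given $g\in B_G$, replace $Z'$ by the normalization of $gZ'$.

For (S2), keep $Z'$. The condition on $\inj$ follows from Proposition~\ref{prop:nondiv}. For (ii), apply Proposition~\ref{prop:avoid} to $y,\psi,Z',\hf_{q'}$ with parameters $(R_{j+1},\delta_{j+1})$. A vector persistent as in that proposition would violate (ii) at $s=0$, because $b>A_2$. So (ii) at level $j+1$ fails on a set of measure at most $1/R_{j+1}\le\kappa/2$.

For (S3), take $Z'=Z$ and argue in the same way for $x,\phi,\hf_q$, with parameters $(R_0,\delta_0)$. Here persistent vectors are excluded by our assumption.

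For (S4), suppose that $(y,q_1),(y,q_2)\in\widehat\Omega_n$ and $0<\|q_1-q_2\|\le\epsilon$. By \eqref{eq:lower} we have $q_2\neq-q_1$, so $\hf_{q_1}\cap\hf_{q_2}\subsetneq\hf_{q_1}$. If $Z'$ is the tuple for $(y,q_1)$, then $\|Z'\wedge q_2\|\le2C^n\epsilon$. Lemma~\ref{lem:intersect} gives $p\in\Pc(y)$ with $\hf_p\subsetneq\hf_{q_1}$, \ $\|p\|<Q^b=R_n$ and $\|Z'\wedge p\|<\epsilon^{1/b}=\delta_n$. This contradicts (ii).

So each fiber of $\widehat\Omega_n$ is an $\epsilon$-separated subset of a ball of radius $C^nQ$. Thus (S4) holds with $P=\epsilon^{-\star}$, and Lemma~\ref{lem:stab} applies.
\end{proof}

\begin{propos}\label{prop:upgrade}
There is a constant $A_3$ with the following property. Suppose that $\phi(\I)x$ meets $X_{1/Q}$, that $0<\epsilon\le Q^{-A_3}$, and that a proper $q\in\Pc(x)$ is $(Q,\epsilon)$-persistent. Then there is a proper $p\in\Pc(x)$ such that either
\begin{enumerate}
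\item $p$ $(QV)^{A_3}$-traps $\phi$, or
\item $p$ is fixed by $G$, \ $\|p\|\le Q^{A_3}$ and $\|Z\wedge p\|\le\epsilon^{1/A_3}$.
\end{enumerate}
\end{propos}

\begin{proof}
We use induction on $d$; for $d=1$ there is no such $q$. Put $Q_i=Q^{a^i}$ and $\epsilon_i=Q^{-a^{2d+1-i}}$, so that $\epsilon_i\le Q_i^{-a}$ for $i\le d$. We may assume that $q$ is $(Q_0,\epsilon_0)$-persistent.

Starting from $q$, replace a $(Q_i,\epsilon_i)$-persistent vector by a $(Q_{i+1},\epsilon_{i+1})$-persistent vector representing a proper subalgebra of its algebra, for as long as this is possible. The process stops at some $i<d$, with a vector $q_1$. If $q_1$ is not fixed by $G$, Lemma~\ref{lem:minimal} gives (1).

Suppose $q_1$ is fixed by $G$. Put $\nu=\|q_1\|$ and $\theta=\|Z\wedge q_1\|$, so that $Q^{-\star}\le\nu\le Q^\star$ and $\theta<1$. If $\theta\le\epsilon^{1/2}$, then (2) holds. Assume that $\theta>\epsilon^{1/2}$.

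The group $N$ of $\nf=\hf_{q_1}\subset\hf_q$ is a nontrivial normal member of $\Hc$. We use bars for images in $\bar G=G/N$, with the quotient norm. The map $X\to\bar X=G/N\Gamma$ is a Riemannian submersion with fibers of volume $\nu$. So $\bar\Gamma$ is a lattice of covolume $\vol(X)/\nu$. The vectors $\bar p\in\Pc(\bar x)$ correspond equivariantly to the vectors $p=\bar p\wedge q_1\in\Pc(x)$ with $\hf_p\supset\nf$. If $\bar Z$ is the normalized image of $Z$, then
\begin{equation}\label{eq:quot}
\|p\|=\nu\|\bar p\|,\qquad\|w\wedge p\|=\nu\|\bar w\wedge\bar p\|,\qquad\|Z\wedge p\|=\theta\|\bar Z\wedge\bar p\|.
\end{equation}
In particular $\bar q$ is proper and $(Q^\star,\epsilon^{1/2})$-persistent.

We also have $\inj(\bar y)\ge Q^{-\star}$ for $y\in X_{1/Q}$. Indeed, let $0\ne w\in\nf^\perp$ with $\exp(w)y\in Ny$. The points $\exp(jw)y$, for integers $0\le j\le c/(Q\|w\|)$, are the centers of disjoint balls of radius $c/Q$ in the leaf $Ny$. Their number is therefore $\ll\nu Q^d$, and $\|w\|\ge Q^{-\star}$.

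The exponents denoted by $\star$ so far do not depend on $A_3$. So for $A_3$ large the inductive hypothesis applies to $\bar q$. By \eqref{eq:quot}, each of its two conclusions lifts to $X$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $\rho$ be as in Proposition~\ref{prop:nondiv}, and let $c<r_0$ be a small constant.

\emph{Suppose first that $\rho<c\eta$.} Choose $W\in\Wc(x)$, of dimension $k$ say, such that $q=q_W$ satisfies $\sup\|\phi q\|\le(2\rho)^k$. The vector $q$ is not fixed by $G$: otherwise \eqref{eq:mink}, applied at a point of $X_\eta$, would give $\eta\ll\rho$. Put
\[
\widehat\Omega_j=\{(y,q')\in\widehat X:\inj(y)\ge C^{-j-1}\rho,\ \|q'\|\le C^{j+1}\rho^k\}.
\]
For $C$ large, (S1) is clear, and (S2) and (S3) follow from Proposition~\ref{prop:nondiv}. The constant $C$ does not depend on $c$.

If $(y,q')\in\widehat\Omega_n$, then $q'=\pm q_{W'}$ with $W'\in\Wc(y)$. By \eqref{eq:mink}, $W'$ is spanned by elements of $\Lc(y)$ of norm $\ll\rho$. For $c$ small these elements are $\gg\rho$ apart, so there are $O(1)$ of them. Thus (S4) holds with a parameter $\ll1/\rho\ll1/\inj(x)$. Lemma~\ref{lem:stab} gives alternative (2).

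\emph{Suppose now that $\rho\ge c\eta$.} By Proposition~\ref{prop:nondiv}, $\phi(\I)x$ meets $X_{\eta/C}$ for some constant $C\ge4$. Also, for $A$ large, $\phi(s)x\in X_{\eta^A}$ outside a set of measure $\eta/2$. For integers $j\ge0$ with $2^j\le R$, put
\[
Q_j=C2^j/\eta,\qquad\epsilon_j=\vare(2^j).
\]
For $A$ large we have $\epsilon_j\le Q_j^{-A_2^2A_3}$. Since $\vare$ is non-increasing, every $s$ for which $\phi(s)x$ is not $(\vare,R)$-Diophantine lies in one of the sets $\Exc(Q_j,\epsilon_j)$ of Proposition~\ref{prop:avoid}, with $\hf=\gf$.

If $|\Exc(Q_j,\epsilon_j)|\le1/Q_j$ for every $j$, these sets have total measure at most $\eta/2$, and (1) holds. Otherwise, for some $j$, Proposition~\ref{prop:avoid} gives a proper $(Q_j^{A_2},\epsilon_j^{1/A_2})$-persistent vector. Apply Proposition~\ref{prop:upgrade} to it. Its first conclusion gives (2). In its second conclusion $p=\pm v_H$ for a proper normal $H\in\Hc$, which is nontrivial because $\|Z\wedge p\|<1$. This gives (3) with $\tau=2^j$. \qed

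\section{Arithmetic quotients}\label{sec:arith}

We now prove Theorem~\ref{thm:arith}, in the notation of \cite{LMMS}. Thus $\mathbf G\subset\SL_N$ and $\Gamma\subset\SL_N(\Z)$, and $\Hc$ now consists of the connected $\mathbb Q$-subgroups whose radical is unipotent. The vector $\mathbf v_{\mathbf H}$ is primitive integral, and $|g|=\max(\|g\|,\|g^{-1}\|)$. Exponents depend only on $N$; implicit constants may also depend on $G$ and $\Gamma$.

For $\mathbf H\in\Hc$, let $\mathbf L$ be the identity component of the stabilizer of $\mathbf v_{\mathbf H}$ in $\mathbf G$. Let $\mathbf M$ be the largest subgroup of $\mathbf L$ in $\Hc$. Then $\mathbf L/\mathbf M$ is a torus, $\mathbf H\subset\mathbf M$, and $\mathbf M\ne\mathbf G$ unless $\mathbf H$ is normal.

The proof in \cite[\S7]{LMMS}, together with \cite[Thm.~6.3]{LMMS}, shows the following. If alternatives (1) and (3) of \cite[Thm.~1.4]{LMMS} fail, then there is a non-normal $\mathbf H\in\Hc$ with
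\[
\|u(e^k\xi)g\mathbf v_{\mathbf H}\|\le E_1(|g|^A+e^{At})\eta^{-A}\qquad\text{for all }|\xi|\le1.
\]
Alternative (2) is then obtained for $\mathbf M$ from \cite[Prop.~5.8]{LMMS}. So it suffices to sharpen that proposition as follows.

\begin{propos}
If $|g|\le P$ and $\|u(t)g\mathbf v_{\mathbf H}\|\le P$ for $|t|\le T$, then for $|t|\le T$
\[
\|u(t)g\mathbf v_{\mathbf M}\|\ll P^\star,\qquad\|z\wedge u(t)g\mathbf v_{\mathbf M}\|\ll P^\star/T.
\]
\end{propos}

\begin{proof}
By non-divergence and reduction theory \cite[Thm.~5.2, Lemma~2.8]{LMMS}, for half of the $t\in[-T,T]$ we can write $u(t)g=b_t\gamma_t$, with $\gamma_t\in\Gamma$ and $|b_t|\ll P^\star$. The integer vectors $\gamma_t\mathbf v_{\mathbf H}$ have norm $\ll P^\star$. The stabilizer of $\mathbf v_{\mathbf H}$ has bounded degree, hence boundedly many components. So $\gamma_t$ lies in a single coset $\gamma_{t_0}\mathbf L$ for all $t$ in a set $E\ni t_0$ of measure $\gg TP^{-\star}$.

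Replacing $(g,\mathbf H)$ by $(g\gamma^{-1},\gamma\mathbf H\gamma^{-1})$, for $\gamma\in\Gamma$, does not affect the conclusion. We may therefore assume that $\gamma_t\in\mathbf L$ on $E$, that $\gamma_{t_0}=e$, and that $\|\mathbf v_{\mathbf H}\|\ll P^\star$. Then $\|\mathbf v_{\mathbf M}\|\ll P^\star$ by \cite[Lemma~4.8]{LMMS}.

By \cite[\S2.1]{LMMSW}, $\mathbf M$ is the stabilizer in $\SL_N$ of the line through an integer vector $w$ with $\|w\|\ll P^\star$, in one of finitely many integral representations depending only on $N$. As $\mathbf M$ has no nontrivial characters, it fixes $w$. The space $W$ of $\mathbf M$-fixed vectors is rational. Over $\mathbb C$ it has a basis of unit eigenvectors $e_i$ for $\mathbf L$, with characters $\chi_i$.

For $t\in E$ we have $u(t)ge_i=\chi_i(\gamma_t)b_te_i$ and $\prod_i\chi_i(\gamma_t)=\pm1$. Hence $\prod_i\|u(t)ge_i\|\ll P^\star$ on $E$. By the Remez inequality, there is a point of $E$ at which every factor is $\gg P^{-\star}$ times its supremum on $[-T,T]$. Each supremum is $\gg P^{-\star}$, as one sees at $t_0$. So each supremum is $\ll P^\star$, and $|\chi_i(\gamma_t)|\ll P^\star$ on $E$.

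The characteristic polynomial of $\gamma_t|_W$ has integer coefficients, so $\gamma_t|_W$ takes $\ll P^\star$ values on $E$. After shrinking $E$ and making one more replacement, with $\gamma\in\mathbf L$, we may assume that $\gamma_t\in\mathbf M$ for $t\in E$. Then $u(t)gw$ and $u(t)g\mathbf v_{\mathbf M}$ have norm $\ll P^\star$ on $E$, and hence on $[-T,T]$. This is the first estimate.

By Markov's inequality, the derivative of $u(t)gw$ has norm $\ll P^\star/T$. For $t\in E$ this gives $\|(\Ad(b_t^{-1})z)\cdot w\|\ll P^\star/T$. The map $\xi\mapsto\xi\cdot w$ on $\mathfrak{sl}_N$ has an integer matrix with entries $\ll P^\star$, so its nonzero singular values are $\gg P^{-\star}$. Its kernel is $\mathrm{Lie}(\mathbf M)$. Thus $\Ad(b_t^{-1})z$ is within distance $\ll P^\star/T$ of $\mathrm{Lie}(\mathbf M)$. This proves the second estimate on $E$, and the Remez inequality extends it to $[-T,T]$.
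\end{proof}

\begin{thebibliography}{LMMSW}

\bibitem[BG]{BG} Yu.~Brudnyi and M.~Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

\bibitem[BZ]{BZ} C.~D.~Buenger and C.~Zheng, \emph{Non-divergence of unipotent flows on quotients of rank one semisimple groups}, arXiv:1408.2591.

\bibitem[CG]{CG} L.~Corwin and F.~Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge Univ. Press, 1990.

\bibitem[Da]{Da} S.~G.~Dani, \emph{On invariant measures, minimal sets and a lemma of Margulis}, Invent. Math. 51 (1979).

\bibitem[DM]{DM} S.~G.~Dani and G.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).

\bibitem[vdDM]{vdDM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

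\bibitem[KM]{KM} D.~Kleinbock and G.~Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem[LMMS]{LMMS} E.~Lindenstrauss, G.~Margulis, A.~Mohammadi and N.~Shah, \emph{Quantitative behavior of unipotent flows and an effective avoidance principle}, J. Anal. Math. 153 (2024), 1--61; arXiv:1904.00290.

\bibitem[LMMSW]{LMMSW} E.~Lindenstrauss, G.~Margulis, A.~Mohammadi, N.~Shah and A.~Wieser, \emph{An effective closing lemma for unipotent flows}, arXiv:2410.19305.

\bibitem[MO]{MO} A.~Mohammadi and H.~Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic $3$-manifold}, Compos. Math. 159 (2023).

\bibitem[Mo]{Mo} C.~C.~Moore, \emph{The Mautner phenomenon for general unitary representations}, Pacific J. Math. 86 (1980).

\bibitem[Na]{Na} F.~Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994).

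\bibitem[Ra]{Ra} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[SS]{SS} A.~Sanchez and J.~Seong, \emph{An avoidance principle and Margulis functions for expanding translates of unipotent orbits}, arXiv:2206.12019.

\end{thebibliography}
\end{document}
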